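\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Roth's inequality with an explicit error term\\ for values of $E$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
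\maketitle

\begin{abstract}
Fischler and Rivoal proved that if an $E$-function with rational coefficients takes an irrational value at a rational point, then this value has irrationality exponent~2. We replace the $\eps$ in their inequality by $c(\log\log q)^{-1/(m+1)}$, where $m$ is the order of a possibly inhomogeneous differential equation of the function. Zudilin had obtained such a bound at regular points, assuming algebraic independence when $m\ge3$. We also obtain an error term of this shape for products of linear forms over the whole field generated by such values, with an exponent that depends only on the dimension of a differential Galois group. The main tool is a version of Shidlovskii's lemma for graded Pad\'e approximants whose constant is polynomial in the grading.
\end{abstract}

\section{Introduction}

By Roth's theorem \cite{roth}, a real algebraic irrational number $\xi$ satisfies
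\begin{equation}\label{eqroth}
\Big|\xi-\frac pq\Big|\ge \frac1{q^{2+\eps(q)}}\qquad(p,q\in\Z,\ q\ge3)
\end{equation}
for some function $\eps(q)$ that tends to $0$. No explicit such function is known when $\xi$ has degree at least 3, although $\eps(q)=O(\log\log q/\log q)$ is admissible for almost all real numbers. More can be said about the exponential function. For $\xi=e^r$ with $r\in\Q^*$, one may take $\eps(q)=c/\log\log q$ \cite{bundschuh}. For linear forms of height $H$ in several such numbers, Baker \cite{baker} obtained an error term $c/\sqrt{\log\log H}$. It is natural to ask for similar estimates for Siegel's $E$-functions \cite{siegel}.

\begin{defi}
In this paper, an $E$-function is a series $f(z)=\sum_{k\ge0}a_kz^k/k!\in\Q[[z]]$ that satisfies a non-zero linear differential equation over $\Q(z)$, and such that $|a_k|$ and the least common denominator of $a_0,\dots,a_k$ are at most $C^{k+1}$ for some constant $C$.
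\end{defi}

Thus our $E$-functions have rational coefficients and are meant in the strict sense. They are entire, and form a ring stable under differentiation and under $z\mapsto rz$ for $r\in\Q$.

Fischler and Rivoal \cite{FR} proved that every irrational value of an $E$-function at a rational point satisfies \eqref{eqroth} with $\eps(q)\to0$; see \cite{AF} for a recent account of the subject. They note that their constants are computable in principle, but give no rate. Our first result provides one.

\begin{theo}\label{th1}
Let $f$ be an $E$-function that satisfies a linear differential equation of order $m$ over $\Q(z)$, homogeneous or not. Let $r\in\Q$ be such that $f(r)\notin\Q$. Then there exists $c=c(f,r)>0$ such that, for all integers $p$ and $q\ge3$,
$$
\Big|f(r)-\frac pq\Big|\ge q^{-2-c(\log\log q)^{-1/(m+1)}}.
$$
\end{theo}

The closest earlier result is due to Zudilin \cite{Z95}, who worked out a method sketched by Chudnovsky \cite{chud}. With $m$ minimal, he obtained this bound under two assumptions: $r$ is not a singularity of the equation, and either $m\le2$ or $f,f',\dots,f^{(m-1)}$ are algebraically independent. Theorem~\ref{th1} needs neither. For instance, it is pointed out in \cite{FR} that ${}_1F_2[1/2;1/3,2/3;z^2]$ is not covered by Zudilin's theorem, that $m=3$ for this function, and that its values on $\Q^*$ are irrational. These values therefore satisfy \eqref{eqroth} with $\eps(q)=c(\log\log q)^{-1/4}$.

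The order $m$ is not always the right parameter, and the method is not limited to one number. Let $f_1,\dots,f_k$ be $E$-functions that occur among the components of a solution of a homogeneous linear differential system over $\C(z)$. Let $g$ be the dimension of its differential Galois group, that is, the transcendence degree of its Picard--Vessiot field over $\C(z)$. Let $r\in\Q^*$, possibly a singularity of the system, and put
$$\mathbb E=\Q\big(f_1(r),\dots,f_k(r)\big).$$
We write $|x|$ for the supremum norm of a vector $x$.

\begin{theo}\label{th2}
Let $L_1,\dots,L_n$ be linearly independent linear forms in $n\ge2$ variables with coefficients in $\mathbb E$. There exist $c>0$ and finitely many proper subspaces of $\Q^n$ such that every $x\in\Z^n$ outside these subspaces, with $|x|\ge3$, satisfies
$$
|L_1(x)\cdots L_n(x)|\ge |x|^{-c(\log\log|x|)^{-1/(g+2)}}.
$$
\end{theo}

\begin{theo}\label{th3}
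Let $\xi_1,\dots,\xi_n\in\mathbb E$ be linearly independent over $\Q$, and let $\gamma=1/(g+2)$. There exists $c>0$ such that, for every $x\in\Z^n$ with $H=|x|\ge3$,
$$
|x_1\xi_1+\dots+x_n\xi_n|\ge\frac{H^{1-c(\log\log H)^{-\gamma}}}{\prod_{j=1}^n\max(1,|x_j|)}.
$$
If $\xi_j=f_j(r)$ and $f_j$ satisfies a homogeneous equation of order $m_j$ for each $j$, then this holds also with $1/\gamma=2+\sum_j(m_j-1)$.
\end{theo}

The last assertion contains Baker's exponent $1/2$ for exponentials. It also contains the exponent $1/(n^2-n+2)$ that Zudilin \cite{Z96} obtained for a restricted class of systems of order $n$. The first assertion shows that \emph{every} irrational element of $\mathbb E$ satisfies \eqref{eqroth} with $\eps(q)=c(\log\log q)^{-1/(g+2)}$. The exponent is thus $1/3$ throughout $\Q(e)$, for example for $e+e^2+\dots+e^m$ however large $m$ is. It is $1/5$ throughout $\Q(J_0(r),J_0'(r))$, where $J_0$ is Bessel's function.

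Two natural statements are not reached here. We do not know whether Baker's exponent $1/2$ holds for all $E$-functions; we obtain it when the invariant $\rho$ of Definition~\ref{defpres} below is zero (see Remark~\ref{remhalf}). We also do not treat algebraic coefficients or algebraic points, so that $e^{\sqrt2}$ is not covered. Weaker measures for such numbers are given in \cite{FRliou}.

\medskip

All three theorems follow from one estimate, Theorem~\ref{thmain}. As in \cite{chud,Z95,FR}, we use graded Pad\'e approximants, whose coefficients are polynomials of large degree $N$ in auxiliary variables. The construction differs from theirs in three ways. First, the auxiliary variables are not independent. They are the minors of a particular solution of the dual system, with all their algebraic relations, and this is why the exponent is governed by a transcendence degree. Second, the zero estimate is proved with reduced bases of $\Q[z]$-modules. Its constant is polynomial in $N$, so that $N$ may grow with $q$. Third, we produce a non-vanishing approximant without regard to its height, and only then make its height small by a relative form of Siegel's lemma.

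In \S\ref{secpre} we collect the known results we use. The zero estimate is proved in \S\ref{secshid}, apart from a non-degeneracy statement which is postponed to \S\ref{secnondeg}. The main results are deduced in \S\ref{secmain}.

\section{Prerequisites}\label{secpre}

We write $\theta=z\,d/dz$, and $\ord_0$ for the order of vanishing at $0$.

\subsection{Presentations of matrices of values}

We use the following result of Andr\'e \cite[Th\'eor\`emes 4.2 and 4.3]{andre}.

\begin{thmx}\label{thandre}
Every $E$-function is annihilated by a non-zero operator in $\overline\Q[z,d/dz]$ which has no finite singularity other than $0$, and for which $0$ is at worst a regular singularity.
\end{thmx}

When it is made monic in $\theta$, such an operator has polynomial coefficients. Applying a $\Q$-linear projection $\overline\Q\to\Q$, we may take them in $\Q[z]$. Hence for any $E$-function $f$, the functions $\theta^if$, $i\ge0$, generate a finitely generated $\Q[z]$-module.

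\begin{defi}\label{defpres}
A \emph{presentation} of a matrix $\Xi\in M_{s,n}(\R)$ consists of an $s\times\ell$ matrix $F$ of $E$-functions, a matrix $A\in M_\ell(\Q[z])$ and a matrix $B\in M_{\ell,n}(\Q)$ of rank $n$, such that
$$\theta F=FA,\qquad \Xi=F(1)B.$$
Let $U$ be the $\ell\times n$ matrix defined by $\theta U=-AU$ and $U(1)=B$. The \emph{dimension} $\rho$ of the presentation is the transcendence degree over $\Q(z)$ of the field generated by the quotients of the non-zero $n\times n$ minors of $U$.
\end{defi}

The entries of $U$ lie in $\Q[[z-1]]$ and are holomorphic for $|z-1|<1$. Since $\theta(FU)=0$, we have
\begin{equation}\label{eqFU}
F(z)U(z)=\Xi .
\end{equation}

\begin{prop}\label{proppres}
Let $G$ be an $s\times n$ matrix of $E$-functions such that the columns of $G(1)$ are linearly independent over $\Q$. Let $\Lambda$ be the $\Q[z]$-module generated by the columns of the matrices $\theta^iG$, $i\ge0$. Then $\Lambda$ is free of finite rank, and any basis of $\Lambda$ forms the columns of the matrix $F$ in a presentation of $G(1)$.
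\end{prop}

\begin{proof}
The module $\Lambda$ is torsion-free, and finitely generated by Theorem~\ref{thandre}, so it is free. It is stable under $\theta$, which gives $A$. We have $G=FB(z)$ for a polynomial matrix $B(z)$, and $B(1)$ has rank $n$ by the assumption on $G(1)$.
\end{proof}

\subsection{Reduced bases and Siegel's lemma}\label{ssecred}

The degree of a rational function is the degree of its numerator minus that of its denominator. The degree of a vector is the largest degree of its entries. Any finitely generated $\Q[z]$-module $\cE\subset\Q(z)^a$ has a \emph{reduced basis} $v_1,\dots,v_\omega$, that is, a basis whose leading coefficient vectors are linearly independent (see \cite{forney}; it suffices to minimize $\sum\deg v_i$). For such a basis and $p_i\in\Q[z]$,
$$
\deg\sum_ip_iv_i=\max_i(\deg p_i+\deg v_i),\qquad \sum_i\deg v_i=\deg(v_1\wedge\dots\wedge v_\omega).
$$
We denote the last number by $\deg\cE$. If $\cE'\subset\cE$ is a submodule of the same rank, then
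\begin{equation}\label{eqindex}
\deg\cE'=\deg\cE+\dim_\Q(\cE/\cE').
\end{equation}

The next lemma is close to the version of Siegel's lemma used by Faltings \cite{faltings}.

\begin{lem}\label{lemsiegel}
Let $\cL\subset\Q^a$ be a subspace defined by linear equations with integer coefficients of absolute value at most $X$, where $X\ge1$. Let $\cL'$ be a subspace of $\cL$ of codimension at least $T\ge1$. Then $\cL\setminus\cL'$ contains an integer vector of norm at most $(aX)^{a/T}$.
\end{lem}

\begin{proof}
By the theorem of Bombieri and Vaaler \cite{BV} and Hadamard's inequality, $\cL$ has a basis of integer vectors the product of whose norms is at most $(aX)^a$. Each of these norms is at least 1, and at least $T$ of the vectors lie outside $\cL'$.
\end{proof}

\section{A version of Shidlovskii's lemma for graded approximants}\label{secshid}

\subsection{Setting}\label{ssecsetting}

Let $L_1,\dots,L_s$ be linearly independent real linear forms in $n$ variables. We assume that their matrix $\Xi$ has a presentation $(F,A,B)$, of dimension $\rho$, and we denote by $F_i=(F_{i1},\dots,F_{i\ell})$ the $i$-th row of $F$. Until the end of \S\ref{ssecend}, implied constants depend only on this presentation.

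We use slopes in the manner of Faltings and W\"ustholz \cite{FW}. Let $w\in\R_{\ge0}^s$. For a subspace $W\subset\Q^n$, let $\wt_w(W)$ be the largest value of $\sum_{i\in I}w_i$, where $I$ is such that the forms $L_i$, $i\in I$, are linearly independent on $W\otimes\R$. We put
$$\mu(w)=\min_{W\ne0}\frac{\wt_w(W)}{\dim W}.$$
Let $\rk_t(W)$ be the rank of $L_1,\dots,L_t$ on $W\otimes\R$. If $w_1\ge\dots\ge w_s\ge w_{s+1}=0$, then the greedy choice of $I$ is optimal, so that
\begin{equation}\label{eqwt}
\wt_w(W)=\sum_{t=1}^s(w_t-w_{t+1})\rk_t(W).
\end{equation}

In this section $N$ is a sufficiently large integer, $K$ is a real number, and $K_1,\dots,K_s$ are integers with $K\ge K_1\ge\dots\ge K_s\ge K_{s+1}=0$.

\subsection{The module of graded approximants}\label{ssecmodule}

Let $\pi_1,\dots,\pi_p$ be the $n\times n$ minors of $U$. Let $R_N\subset\Q[[z-1]]$ be the $\Q[z]$-module generated by the monomials of degree $N$ in these minors. It is free, of rank $h=h(N)$ say. The function $h(N)$ is the Hilbert function of a projective variety of dimension $\rho$ over $\Q(z)$. Therefore
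\begin{equation}\label{eqhilbert}
h(N)=O(N^\rho),\qquad h(N)-h(N-1)=O(h(N)/N).
\end{equation}
The vector of minors satisfies a system $\theta\pi=A^*\pi$ with $A^*\in M_p(\Q[z])$. Hence $R_N$ is stable under $\theta$. The eigenvalues of $\theta$ on $R_N/zR_N$ are sums of $N$ eigenvalues of $A^*(0)$, so they are $O(N)$.

We say that a polynomial in $\Z[z]$ has \emph{size} at most $D$ if its degree is at most $D$ and its coefficients are at most $e^D$ in absolute value.

\begin{lem}\label{lembasis}
There exist monomials $b_1,\dots,b_h$ of degree $N$ in the $\pi_j$, linearly independent over $\Q(z)$, and a non-zero $\delta\in\Z[z]$, such that every monomial of degree $N$ equals $\delta^{-1}\sum_\alpha\varphi_\alpha b_\alpha$ for some $\varphi_\alpha\in\Z[z]$. Moreover $\delta$ and the $\varphi_\alpha$ have size $N^{O(1)}$.
\end{lem}

\begin{proof}
Fix finitely many homogeneous generators, with coefficients in $\Z[z]$, of the ideal of homogeneous relations between the $\pi_j$ over $\Q(z)$. Their products by monomials span the relations of degree $N$. The coefficient matrix of these products has $N^{O(1)}$ rows and columns, and its entries lie in a fixed finite set. All its minors therefore have size $N^{O(1)}$. Take for $\delta$ a non-zero minor of maximal order ($\delta=1$ if there is no relation), and for the $b_\alpha$ the monomials indexing the columns not used in it. The lemma follows from Cramer's rule.
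\end{proof}

Any $v\in R_N^\ell$ can be written uniquely as $v=\sum_\alpha b_\alpha P_\alpha$ with $P_\alpha\in\delta^{-1}\Q[z]^\ell$. This identifies $R_N^\ell$ with a module lying between $\Q[z]^{\ell h}$ and $\delta^{-1}\Q[z]^{\ell h}$, and defines $\deg v=\max_\alpha\deg P_\alpha$. Put
$$
\cN=\big\{v\in R_N^\ell:\ v=Ux\text{ for some }x\in\Q[[z-1]]^n\big\},\qquad\nabla v=\theta v+Av.
$$
Since $\nabla(Ux)=U\theta x$, the module $\cN$ is stable under $\nabla$.

Choose $n$ rows of $U$ that form a matrix $U_0$ with $\det U_0(1)\ne0$, and let $v^0$ denote the corresponding $n$ entries of a vector $v$. If $v=Ux$ then $x=U_0^{-1}v^0$, so $\cN$ embeds into $R_N^n$. On the other hand, the non-zero entries of $U\adj(U_0)$ are minors of $U$ up to sign, so $\cN$ contains $U\adj(U_0)R_{N-1}^n$. Thus the rank $\omega$ of $\cN$ satisfies
\begin{equation}\label{eqomega}
nh(N-1)\le\omega\le nh(N).
\end{equation}

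A vector $v\in R_N^\ell$ belongs to $\cN$ if and only if all minors of order $n+1$ of the matrix $(U\,|\,v)$ vanish. We expand these minors along the last column and apply Lemma~\ref{lembasis} in degree $N+1$. In this way we find an integer $D=N^{O(1)}$, with $D\ge\deg\delta$, such that:
\begin{itemize}
\item[$(a)$] $\cN$ is defined in $R_N^\ell$ by linear equations in the entries of the $P_\alpha$, whose coefficients are polynomials in $\Z[z]$ of size at most $D$;
\item[$(b)$] $\cN$ contains $\omega$ linearly independent vectors of degree at most $D$;
\item[$(c)$] $\deg\nabla v\le\deg v+D$ for every $v\in R_N^\ell$.
\end{itemize}
Here $(b)$ follows from $(a)$ by Cramer's rule, after increasing $D$. For $(c)$, apply Lemma~\ref{lembasis} to the monomials that occur in the $\theta b_\alpha$.

We now impose the Pad\'e conditions. Let $\widehat R=R_N\otimes_{\Q[z]}\Q[[z]]$, on which $\theta$ acts by Leibniz' rule. Define
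$$
\Psi_i(v)=\sum_{l=1}^\ell v^{(l)}\otimes F_{il}\in\widehat R,\qquad
\cE=\big\{v\in\cN:\ \Psi_i(v)\in z^{K_i}\widehat R\text{ for }1\le i\le s\big\},
$$
where $v^{(1)},\dots,v^{(\ell)}$ are the entries of $v$. From $\theta F=FA$ we get $\theta\Psi_i(v)=\Psi_i(\nabla v)$, so $\cE$ is stable under $\nabla$. Moreover
\begin{equation}\label{eqcolength}
z^{K_1}\cN\subset\cE,\qquad\dim_\Q(\cN/\cE)\le h\sum_iK_i.
\end{equation}

\subsection{The zero estimate}

\begin{prop}\label{propzero}
There exist integers $-D\le M_1\le\dots\le M_n\le K+D$ with the following properties.
\begin{itemize}
\item[$(i)$] We have $\sum_jM_j\le\sum_iK_i+O(K/N)+N^{O(1)}$.
\item[$(ii)$] If $1\le j\le n$ and $W\subset\Q^n$ is a subspace of dimension less than $j$, then there exists $Ux\in\cE$ of degree at most $M_j+\omega D$ such that $x(1)\notin W$.
\item[$(iii)$] We have $M_1\ge\mu(K_1,\dots,K_s)-N^{O(1)}$.
\end{itemize}
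\end{prop}

\begin{proof}
Let $v_1,\dots,v_\omega$ be a reduced basis of $\cE$, with degrees $d_1\le\dots\le d_\omega$, and write $v_i=Ux_i$. We have $d_1\ge-\deg\delta\ge-D$. From $(b)$, \eqref{eqindex} and \eqref{eqcolength} we obtain
$$d_\omega\le K+D,\qquad\sum_id_i\le\omega D+h\sum_iK_i.$$
Since $N$ is large, \eqref{eqhilbert} and \eqref{eqomega} give $\omega>(n-1)h$. We may therefore define $M_j=d_{(j-1)h+1}$. Then
$$\sum_id_i\ge h\sum_jM_j-(nh-\omega)M_n,$$
and $(i)$ follows because $0\le nh-\omega=O(h/N)$.

Let $\cE_u$ be the module generated by $v_1,\dots,v_u$. If $u=\omega$, or if $d_{u+1}>d_u+D$, then $\cE_u$ is stable under $\nabla$, by $(c)$ and because the basis is reduced. Taking the first such $u$ from a given index $i$ onwards, we see that
\begin{equation}\label{eqstable}
\text{for every $i$ there exists $u\ge i$ with }\nabla\cE_u\subset\cE_u\text{ and }d_u\le d_i+\omega D.
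\end{equation}

To prove $(ii)$, apply \eqref{eqstable} with $i=(j-1)h+1$, and let $W_0$ be the span of $x_1(1),\dots,x_u(1)$. Let $Ux\in\cE_u$. By stability, $(\theta^kx)(1)\in W_0$ for all $k\ge0$, so all Taylor coefficients of $x$ at 1 lie in $W_0$. Since $U(1)=B$ is injective, we can choose $\dim W_0$ rows of $B$ that are independent on $W_0$. The corresponding entries of $Ux$ then determine $x$. Thus $\cE_u$ embeds into $R_N^{\dim W_0}$, and
$$(j-1)h<u\le h\dim W_0.$$
Hence $\dim W_0\ge j$, and one of $x_1(1),\dots,x_u(1)$ lies outside $W$.

To prove $(iii)$, apply \eqref{eqstable} with $i=1$. The module $\overline\cE_u=\Q(z)\cE_u\cap R_N^\ell$ is a direct summand of $R_N^\ell$, stable under $\nabla$. Put $X=\overline\cE_u\otimes_{\Q[z]}\Q[[z]]$. For $1\le t\le s$, consider the $\Q[[z]]$-linear map
$$(\Psi_1,\dots,\Psi_t):X\to\widehat R^{\,t}.$$
Let $r_t$ be its rank, $X_t$ its kernel, and $Y_t$ the saturation of its image in $\widehat R^{\,t}$. Put $r_0=0$ and $X_0=X$. Theorem~\ref{thnondeg}, applied to the $\Q(z)$-span of $x_1,\dots,x_u$, gives
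\begin{equation}\label{equse}
\sum_{t=1}^s(r_t-r_{t-1})K_t=\sum_{t=1}^s(K_t-K_{t+1})r_t\ge u\,\mu(K_1,\dots,K_s).
\end{equation}

The modules $X/X_t$ and $Y_t$ are free of rank $r_t$. Choose bases. Let $C$ be the matrix of $\nabla$ on $X/X_t$, let $C'$ be that of $\theta$ on $Y_t$, and let $\Gamma$ be that of the injection $X/X_t\to Y_t$. Then $\theta\Gamma=\Gamma C-C'\Gamma$, whence
$$\ord_0\det\Gamma=\tr C(0)-\tr C'(0).$$
Modulo $z$, our two modules are subquotients of $(R_N/zR_N)^\ell$ and $(R_N/zR_N)^t$ respectively. So the eigenvalues of $C(0)$ and $C'(0)$ are $O(N)$. It follows that $\ord_0\det\Gamma\le D'$ for an integer $D'=O(N\omega)$ independent of $t$.

Now let $v\in\cE_u$. Its image lies in $Y_t\cap z^{K_t}\widehat R^{\,t}=z^{K_t}Y_t$. Hence the coordinates of its class in $X/X_t$ vanish to order at least $K_t-D'$. Take a basis of $X$ adapted to the flag $X_0\supset X_1\supset\dots\supset X_s$. In this basis, for each $t$, the $r_t-r_{t-1}$ coordinates of $v$ that correspond to $X_{t-1}/X_t$ vanish to order at least $K_t-D'$. With \eqref{equse} this yields
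$$
\dim_\Q(\overline\cE_u/\cE_u)\ge\sum_t(r_t-r_{t-1})(K_t-D')\ge u\big(\mu(K_1,\dots,K_s)-D'\big).
$$
Finally $\deg\overline\cE_u\ge-uD$ and $\deg\cE_u\le u(d_1+\omega D)$. By \eqref{eqindex} we conclude that
$$M_1=d_1\ge\mu(K_1,\dots,K_s)-D'-(\omega+1)D.\qedhere$$
\end{proof}

\section{Proof of the main results}\label{secmain}

\subsection{A parametric estimate; choice of parameters}

We keep the setting of \S\ref{ssecsetting}. For $w\in\R_{\ge0}^s$ and $x\in\C^n$, put
$$\|x\|_w=\max\big(|x|,\ e^{w_1}|L_1(x)|,\dots,e^{w_s}|L_s(x)|\big).$$

\begin{theo}\label{thmain}
Let $L_1,\dots,L_s$ be linearly independent forms whose matrix has a presentation of dimension $\rho$. There exists $c>0$ such that, for all $w\in\R_{\ge0}^s$ with $|w|\ge3$ and all non-zero $x\in\Z^n$,
$$\log\|x\|_w\ge\mu(w)-\frac{c\,|w|}{(\log|w|)^{1/(\rho+2)}}.$$
\end{theo}

After permuting the forms we may assume that $w_1\ge\dots\ge w_s$. We may also assume that $w_1$ is large, since $\|x\|_w\ge1$ and $\mu(w)\le w_1$. Define $K$ by $K\log K=w_1$, and put
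$$
K_i=\Big\lfloor\frac{w_i}{\log K}\Big\rfloor,\qquad N=\big\lfloor(\log K)^{1/(\rho+2)}\big\rfloor,\qquad T=\Big\lfloor\frac KN\Big\rfloor.
$$
Any quantity $N^{O(1)}$ is then $O(K/N)$, and
\begin{equation}\label{eqbalance}
K\le N^{\rho+1}K\le w_1/N.
\end{equation}
Let $M_1,\dots,M_n$ be given by Proposition~\ref{propzero}.

\subsection{Construction of integer points}

\begin{prop}\label{proppoint}
If $1\le j\le n$ and $W\subset\Q^n$ is a subspace of dimension less than $j$, then there exists $y\in\Z^n\setminus W$ such that $\log\|y\|_w\le M_j\log K+O(w_1/N)$.
\end{prop}

\begin{proof}
Put $M=M_j+(\omega+1)D+T$, so that $0\le M\le2K$. Let $\cL$ be the $\Q$-vector space of all $v=\sum_\alpha b_\alpha P_\alpha\in\cN$ such that, for all $\alpha$ and $i$,
$$
P_\alpha(z)=\sum_{\nu=0}^Mp_{\alpha,\nu}\frac{z^\nu}{\nu!}\quad\text{with }p_{\alpha,\nu}\in\Q^\ell,\qquad\ord_0(F_iP_\alpha)\ge K_i.
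$$
We take as coordinates the entries of the $p_{\alpha,\nu}$; there are $\ell h(M+1)=O(N^\rho K)$ of them. In these coordinates $\cL$ is defined by linear equations with integer coefficients bounded by $e^{O(K)}$. Indeed, the vanishing conditions read
$$\sum_\nu\binom k\nu F_i^{(k-\nu)}(0)\,p_{\alpha,\nu}=0\qquad(k<K_i),$$
and the entries of $F$ are $E$-functions. In the equations $(a)$ of \S\ref{ssecmodule}, we take the coefficient of each $z^k/k!$. This gives integer coefficients at most $e^D(M+D)^D=e^{O(K)}$.

Let $\cL'$ be the subspace of those $Ux\in\cL$ for which $x^{(k)}(1)\in W$ for all $k<T+D$. We claim that $\cL'$ has codimension at least $T$ in $\cL$.

Let $v^*=Ux^*\in\cE$ be given by Proposition~\ref{propzero}$(ii)$. We have $\delta v^*=\sum_\alpha b_\alpha P_\alpha^*$ with polynomial vectors $P_\alpha^*$ of degree at most $M-T$, and
$$
\sum_\alpha b_\alpha\otimes F_iP_\alpha^*=\delta\,\Psi_i(v^*)\in z^{K_i}\delta\widehat R\subset\bigoplus_\alpha b_\alpha\otimes z^{K_i}\Q[[z]].
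$$
Hence $Q\delta v^*\in\cL$ for every $Q\in\Q[z]$ of degree less than $T$. If $Q\neq0$, then $Q\delta$ vanishes at 1 to some order $k<T+D$. The $k$-th derivative of $Q\delta x^*$ at 1 is a non-zero multiple of $x^*(1)\notin W$, so $Q\delta v^*\notin\cL'$. This proves the claim.

By Lemma~\ref{lemsiegel} and \eqref{eqbalance}, there exists $v=Ux\in\cL\setminus\cL'$ whose coordinates are integers bounded by $H_0$, where
\begin{equation}\label{eqH0}
\log H_0=O(N^\rho K^2/T)=O(N^{\rho+1}K)=O(w_1/N).
\end{equation}
Let $k<T+D$ be the least index such that $x^{(k)}(1)\notin W$, and put
$$\widetilde x=(\det U_0)\,x=\adj(U_0)\,v^0.$$
By Leibniz' rule, $\widetilde x^{(k)}(1)\notin W$.

We first clear denominators. Let $\Delta\ge1$ be a common denominator of the coefficients of $A$ and $B$. The series $\varphi\in\Q[[z-1]]$ such that $\Delta^\nu\varphi^{(\nu)}(1)\in\Z$ for all $\nu\ge0$ form a ring. It contains $z$ and $1/z$. By induction on $\nu$, using $\Delta U'=-z^{-1}(\Delta A)U$, it also contains the entries of $\Delta U$. Now the entries of $M!\,\widetilde x$ are polynomials over $\Z[z]$ in the entries of $U$, of degree less than $n(N+1)$. Therefore
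$$y=M!\,\Delta^{k+n(N+1)}\,\widetilde x^{(k)}(1)\in\Z^n\setminus W.$$

It remains to bound $y$. On the disk $|z-1|\le1/2$ we have $|b_\alpha|\le e^{O(N)}$ and $|P_\alpha|\le e^{3/2}H_0$, so $|\widetilde x|\le H_0e^{O(N)}$. The coefficient of $z^\nu/\nu!$ in $F_iP_\alpha$ is zero for $\nu<K_i$, and at most $H_0e^{O(\nu+1)}$ in absolute value for all $\nu$. Since $K_i!\ge K^{K_i}e^{-K}$, on the same disk we get
$$|F_iP_\alpha|\le H_0e^{O(K)}/K_i!\le H_0e^{O(K)-w_i}.$$
By \eqref{eqFU}, $L_i(\widetilde x)=(\det U_0)\sum_\alpha b_\alpha F_iP_\alpha$. Hence $\|\widetilde x(z)\|_w\le H_0e^{O(K)}$ on the disk. The forms $L_i$ have constant coefficients, so Cauchy's inequality gives
$$\log\|y\|_w\le\log M!+\log k!+\log H_0+O(K)\le(M+k)\log K+\log H_0+O(K).$$
Since $M+k=M_j+O(K/N)$, the result follows from \eqref{eqbalance} and \eqref{eqH0}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmain}}\label{ssecend}

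Let $x\in\Z^n$ be non-zero, and put $y_1=x$. For $j=2,\dots,n$, let $y_j$ be given by Proposition~\ref{proppoint}, with $W$ spanned by $y_1,\dots,y_{j-1}$. Completing $L_1,\dots,L_s$ to a basis with coordinate forms, we obtain
$$1\le|\det(y_1,\dots,y_n)|\ll e^{-w_1-\dots-w_s}\prod_{j=1}^n\|y_j\|_w.$$
Parts $(i)$ and $(iii)$ of Proposition~\ref{propzero} now give
\begin{align*}
\log\|x\|_w&\ge\Big(\sum_iK_i-\sum_{j\ge2}M_j\Big)\log K-O(w_1/N)\\
&\ge M_1\log K-O(w_1/N)\ \ge\ \mu(K_1,\dots,K_s)\log K-O(w_1/N).
\end{align*}
We have $\mu(K_1,\dots,K_s)\log K\ge\mu(w)-\log K$ and $N\gg(\log w_1)^{1/(\rho+2)}$. This proves Theorem~\ref{thmain}.\qed

\subsection{Proof of Theorem~\ref{th1}}

In this subsection and the next two, finitely many small heights may be ignored, by increasing $c$ or by adding exceptional subspaces.

Put $\xi=f(r)$, and apply Proposition~\ref{proppres} to the row $G=(1,f(rz))$. The module $\Lambda$ has rank $\ell\le m+1$. The quotient $\Lambda/\Q[z]$ is torsion-free, because an entire rational function is a polynomial. We can therefore choose a basis of $\Lambda$ that starts with $1$. Then the first column of $A$ is zero, and the first column of $U$ is ${}^t(1,0,\dots,0)$. The non-zero minors of $U$ are among the last $\ell-1$ entries of its second column. Hence $\rho\le m-1$.

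Apply Theorem~\ref{thmain} to the single form $L_1=x_1+\xi x_2$. Since $\xi\notin\Q$, we have $\mu(w)=w/2$. We may assume that $|q\xi-p|\le1$, so that $x=(-p,q)$ has norm $O(q)$. Take
$$w=2(1+\eta)\log q,\qquad\eta=c'(\log\log q)^{-1/(m+1)}.$$
If $c'$ is large enough, then for large $q$ we get $\log\|x\|_w\ge(1+\eta/2)\log q>\log|x|$. It follows that $e^w|q\xi-p|\ge q$, that is, $|\xi-p/q|\ge q^{-2-2\eta}$.\qed

\begin{Remark}\label{remhalf}
This proof gives the exponent $1/(\rho+2)$ for any presentation of $(1,\xi)$. For example, let $\lambda_1,\dots,\lambda_m\in\Q\setminus\Z_{\le0}$ and $\varphi_j={}_1F_1[1;\lambda_j;rz]$, so that $\theta\varphi_j=(rz+1-\lambda_j)\varphi_j+\lambda_j-1$. Let $\xi=\sum_jc_j\varphi_j(1)$ be irrational, with $c_j\in\Q$, and take $F=(1,\varphi_1,\dots,\varphi_m)$. The non-zero minors of $U$ are among the functions $c_je^{r(1-z)}z^{\lambda_j-1}$, whose quotients are algebraic. Thus $\rho=0$, and the exponent is $1/2$ for every $m$.
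\end{Remark}

\subsection{Proof of Theorem~\ref{th2}}\label{ssecth2}

We first show that \emph{Theorem~\ref{thmain} holds with $g$ in place of $\rho$ for any $n$ independent forms in $n$ variables with coefficients in $\mathbb E$.}

Multiplying the forms by non-zero constants leaves $\mu$ unchanged and changes $\log\|x\|_w$ by $O(1)$. So we may assume that their matrix is $G(1)$, where $G$ has entries in $\Q[f_1(rz),\dots,f_k(rz)]$. Apply Proposition~\ref{proppres}. Consider the differential module of the given system, after the substitution $z\mapsto rz$. Then $\Lambda\otimes\C(z)$ is a subquotient of a direct sum of tensor powers of this module, so it is trivialized by the same Picard--Vessiot field (see \cite[Chapter 2]{PS}). Its horizontal vectors are the solutions of $\theta u=-Au$. Therefore the entries of $U$ generate a field of transcendence degree at most $g$ over $\C(z)$. Their Taylor coefficients at 1 are rational, so the same is true over $\Q(z)$, and $\rho\le g$.

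We turn to the theorem. After scaling the forms, we may assume that $|L_i(x)|\le|x|$ for all $x$. Let $x\in\Z^n$ have large norm $H$, and suppose that
$$\prod_i|L_i(x)|<H^{-\eta},\qquad\eta=c'(\log\log H)^{-1/(g+2)}\le1.$$
Choose $w_i\ge0$ such that $|L_i(x)|\le He^{-w_i}$ and $\sum_iw_i=n\tau$, where $\tau=(1+\eta/n)\log H$. Permute the forms so that $w_1\ge\dots\ge w_n$. For subspaces $W\subset\Q^n$, put $\phi(W)=\wt_w(W)-\tau\dim W$. By \eqref{eqwt},
$$\phi(W+W')+\phi(W\cap W')\le\phi(W)+\phi(W').$$
Hence the subspaces that minimize $\phi$ are closed under intersection. Let $V$ be the smallest one. We have $V\ne\Q^n$, because $\phi(\Q^n)=\phi(0)=0$. Any subspace with the same ranks $\rk_1,\dots,\rk_n$ as $V$ is a minimizer of the same dimension, so it equals $V$. There are finitely many permutations and finitely many sequences of ranks. Hence $V$ belongs to a finite set that depends only on the forms. We shall prove that $x\in V$ if $c'$ is large enough.

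Let $J$ be the set of indices $t$ such that $\rk_t(V)=\rk_{t-1}(V)$, where $\rk_0=0$. For $t\in J$, subtract from $L_t$ an $\mathbb E$-linear combination of $L_1,\dots,L_{t-1}$ to obtain a form $L_t'$ that vanishes on $V$. The $L_t'$ are $n-\dim V$ independent forms on $\Q^n/V$; we give $L_t'$ the weight $w_t$. For $W\supset V$, the forms $L_i'$ with $i\in J$ and $i\le t$ have rank $\rk_t(W)-\rk_t(V)$ on $W/V$. The weight of $W/V$ is therefore
$$\wt_w(W)-\wt_w(V)\ge\tau\dim(W/V).$$
So $\mu\ge\tau$ for this new system, and its largest weight lies between $\tau$ and $n\tau$.

Suppose that $x\notin V$. Its class in the lattice $\Z^n/(\Z^n\cap V)$ is then non-zero, and has weighted norm $O(H)$. Theorem~\ref{thmain} gives
$$\log H+O(1)\ge\Big(1+\frac\eta n\Big)\log H-O\big(\log H\,(\log\log H)^{-1/(g+2)}\big),$$
where the implied constants depend only on $L_1,\dots,L_n$. This is impossible for large $c'$.\qed

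\subsection{Proof of Theorem~\ref{th3}}

By symmetry we may assume that $|x_1|=H$. Consider the independent forms $L_1=\sum_j\xi_jx_j$ and $L_j=\xi_jx_j$ for $j\ge2$. By \S\ref{ssecth2}, Theorem~\ref{thmain} applies to them with $g$ in place of $\rho$.

If $\xi_j=f_j(r)$, their matrix is also $G(1)$, where the $j$-th column of $G$ is $f_j(rz)$ times a constant rational vector. These $n$ vectors are independent, so $\Lambda$ is a direct sum of $\theta$-stable modules of ranks at most $m_1,\dots,m_n$. In an adapted basis, the columns of $U$ have disjoint supports, of sizes at most $m_1,\dots,m_n$. Each non-zero minor is then, up to sign, a product of one entry from each column. Hence $\rho\le\sum_j(m_j-1)$. In both cases, Theorem~\ref{thmain} holds with the exponent $\gamma$ of the statement.

Let $\eta=c'(\log\log H)^{-\gamma}\le1$. Put $w_j=\log\big(H/\max(1,|x_j|)\big)$ for $j\ge2$, and define $w_1$ by $\sum_jw_j=n(1+\eta)\log H$. Then $\log H\le w_1\le2n\log H$.

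Let $W\ne0$ be a subspace of $\Q^n$. The form $L_1$ does not vanish on $W$, so it can be completed by $\dim W-1$ of the other forms to a family that is independent on $W$. Each omitted weight is at most $\log H$. Hence $\wt_w(W)\ge(1+\eta)\log H\,\dim W$.

For large $c'$, Theorem~\ref{thmain} thus gives $\|x\|_w\ge H^{1+\eta/2}$. All terms in $\|x\|_w$ other than $e^{w_1}|L_1(x)|$ are $O(H)$. Therefore, for large $H$,
$$|L_1(x)|\ge He^{-w_1}=\frac{H^{1-n\eta}}{\prod_j\max(1,|x_j|)}.$$
This proves Theorem~\ref{th3}.\qed

\section{Proof of non-degeneracy}\label{secnondeg}

It remains to prove the inequality used in \eqref{equse}. It plays the role that the non-degeneracy theorem of \cite[\S5]{FR} plays there. The proof combines Steinmetz's device of multiplying by a large space of monomials \cite{steinmetz} with a minimal counterexample argument, as in Hamidoune's isoperimetric method \cite{hamidoune}. We need only the notation of \S\ref{ssecsetting}.

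Let $\F=\Q((z-1))$, and let $\Omega\subset\Q((z))$ be the field generated over $\Q(z)$ by the entries of $F$. For $x\in\F^n$, put
$$\psi_i(x)=\sum_{l=1}^\ell(Ux)^{(l)}\otimes F_{il}\in\F\otimes_{\Q(z)}\Omega,$$
where $(Ux)^{(l)}$ is the $l$-th entry of $Ux$. Let $S\subset\F^n$ be a finite-dimensional $\Q(z)$-subspace. We denote by $r_t(S)$ the dimension of the $\Omega$-span of the vectors $(\psi_1(x),\dots,\psi_t(x))$, $x\in S$, and we put
$$\wt(S)=\sum_{t=1}^s(K_t-K_{t+1})\,r_t(S).$$
The rank of a matrix does not change when $\Omega$ is extended to $\Q((z))$. So the integers $r_t$ in \eqref{equse} are indeed the $r_t(S)$, with $S$ spanned by $x_1,\dots,x_u$.

\begin{theo}\label{thnondeg}
For every finite-dimensional $\Q(z)$-subspace $S\subset\F^n$,
$$\wt(S)\ge\mu(K_1,\dots,K_s)\dim S.$$
\end{theo}

\subsection{A lemma}

For a finite-dimensional $\Q(z)$-subspace $\mathcal C\subset\F$, we write $\mathcal CS$ for the span of the products $cx$ with $c\in\mathcal C$ and $x\in S$.

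\begin{lem}\label{lemspec}
Let $d$ be the dimension over $\F$ of the $\F$-span of $S$. Then
$$\wt(\mathcal CS)\ge\mu(K_1,\dots,K_s)\,d\,\dim\mathcal C.$$
\end{lem}

\begin{proof}
The elements of $\Omega$ are meromorphic on $\C$. Such a function is rational as soon as it is algebraic, and $\C(z)\cap\Q((z))=\Q(z)$. So $\Q(z)$ is algebraically closed in $\Omega$. In characteristic zero this implies that $\F\otimes_{\Q(z)}\Omega$ is an integral domain. Expansion at $z=1$, followed by multiplication, defines a ring homomorphism from this domain to $\R((z-1))$. By \eqref{eqFU}, it maps $\psi_i(x)$ to $L_i(x)$.

The module $\F S\cap\Q[[z-1]]^n$ is a direct summand of $\Q[[z-1]]^n$. Hence the values at 1 of a basis of it span a subspace $W\subset\Q^n$ of dimension $d$. The matrix of $L_1,\dots,L_t$ on this basis has rank at least $\rk_t(W)$, as we see by putting $z=1$. The same then holds on any $\F$-basis $x_1,\dots,x_d$ of $\F S$, which we choose inside $S$.

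It follows that the matrix $(\psi_i(x_a))_{i\le t,\,a\le d}$ has a non-zero minor of order $\rk_t(W)$. The corresponding columns are linearly independent over the domain $\F\otimes\Omega$. Their products with the elements of a basis of $\mathcal C$ are therefore linearly independent over $\Omega$. Thus $r_t(\mathcal CS)\ge\rk_t(W)\dim\mathcal C$ for every $t$, and the lemma follows from \eqref{eqwt}.
\end{proof}

\subsection{Proof of Theorem~\ref{thnondeg}}

Suppose that the theorem is false, and let $S$ be a counterexample of least dimension. Write $\wt(S)=\tau\dim S$, so that $0\le\tau<\mu(K_1,\dots,K_s)$. Put $\phi(S')=\wt(S')-\tau\dim S'$. Each function $r_t$ is invariant under multiplication by $\F^*$, and satisfies $r_t(S'+S'')+r_t(S'\cap S'')\le r_t(S')+r_t(S'')$. Hence $\phi$ has the same two properties.

Let $c\in\F^*$. We have $\phi(cS)=0$, and $\phi\ge0$ on all subspaces of $cS$ by minimality. So for any $S'$,
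$$\phi(S'+cS)\le\phi(S')+\phi(cS)-\phi(S'\cap cS)\le\phi(S').$$
By induction, $\phi(\mathcal CS)\le0$ for every finite-dimensional $\mathcal C\subset\F$.

Let $x_1,\dots,x_d\in S$ be an $\F$-basis of $\F S$. Choose a finite-dimensional $\Q(z)$-space $\mathcal C_1\subset\F$, containing 1, such that $S\subset\bigoplus_a\mathcal C_1x_a$. Let $\mathcal C_j$ be spanned by the products of $j$ elements of $\mathcal C_1$. Then $\dim\mathcal C_jS\le d\dim\mathcal C_{j+1}$, and Lemma~\ref{lemspec} gives
$$
\mu(K_1,\dots,K_s)\,d\dim\mathcal C_j\le\wt(\mathcal C_jS)\le\tau\dim\mathcal C_jS\le\tau\,d\dim\mathcal C_{j+1}.
$$
Since $\dim\mathcal C_j$ grows at most polynomially in $j$, we have $\liminf_j\dim\mathcal C_{j+1}/\dim\mathcal C_j=1$. Hence $\mu(K_1,\dots,K_s)\le\tau$, which is a contradiction.\qed

\bigskip

\noindent Keywords: $E$-functions, irrationality measures, subspace theorem, graded Pad\'e approximants.

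\medskip

\noindent MSC 2020: 11J82 (Primary), 11J87, 11J91 (Secondary)

\end{document}
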